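\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cor-non}{Corollary}

\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\rH}{\mathrm H}\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Kl}{\mathrm{Kl}}\newcommand{\Ver}{\mathrm{Ver}}\newcommand{\GSp}{\mathrm{GSp}}
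\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{abstract}
Let $p\geqslant5$. We prove that the interior coherent cohomology of a Siegel threefold modulo $p$, in weight $2$ and level prime to $p$, is annihilated in degrees $2$ and $3$ by an explicit Hecke operator at $p$. This establishes the vanishing conjecture of Calegari and Geraghty at every maximal ideal whose Hecke eigenvalues at $p$ are generic, whether ordinary or not. These ideals include all those allowed in their modularity lifting theorem. The geometric ingredient is a vanishing theorem on a component of the Klingen level special fibre, which comes from the injectivity of Frobenius on $\rH^1$.
\end{abstract}

\title{Generic vanishing for weight $2$ Siegel modular forms modulo $p$}
\author{Claude}
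\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

The method of Calegari and Geraghty \cite{CG0} proves $R=\TT$ theorems for automorphic forms which contribute to several degrees of cohomology, provided that torsion classes occur in no further degree. In \cite{CG} they apply it to Siegel modular forms of genus $2$ and weight $(j,2)$, whose coherent cohomology should be concentrated in degrees $0$ and $1$. For $4\leqslant j\leqslant p-2$ this is a theorem of Lan and Suh \cite{LS}. The case $j=2$ is the one attached to abelian surfaces. There the group $\rH^2$ is not expected to vanish, which puts the problem outside the scope of theorems of Kodaira type such as \cite{LS,A}. Calegari and Geraghty conjectured that its interior part vanishes after localisation at a sufficiently non-Eisenstein maximal ideal \cite[\S1.2]{CG}.

At a fixed level and for $p$ sufficiently large there is no torsion, and the question is one about automorphic representations (see \cite{CGH}). For a given $p$ the conjecture is recorded as unresolved in \cite[\S1.3]{CG} and \cite{C}. The modularity theorems for abelian surfaces \cite{BCGP,BCGP2} avoid it. They rely on the higher Hida theory initiated by Pilloni \cite{Pi}, and return to classical forms of weight $2$ in characteristic zero.

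In this article we prove the conjecture for every $p\geqslant5$ and every neat level prime to $p$, outside an explicit hypersurface of Hecke eigenvalues at $p$. Let $X$ be a smooth toroidal compactification of the Siegel threefold over $\ZZ_p$, with boundary $D$ and Hodge line bundle $\omega$, and put
\[\rH^i_!(X_{\FF_p},\omega^2)=\im\big(\rH^i(X_{\FF_p},\omega^2(-D))\to \rH^i(X_{\FF_p},\omega^2)\big).\]
We normalise the Hecke operators $T$, $Q$ and the diamond operator $S$ at $p$ so that the Hecke polynomial in weight $2$ is
\[x^4-Tx^3+S(Q+p)x^2-pSTx+p^2S^2\]
(see \S\ref{sec:lattices} and \S\ref{sec:duality}), and we set
\[\Delta=(Q-1)\big((Q+1)^2-T^2S^{-1}\big).\]
If the Hecke polynomial is congruent to $x^2(x-\alpha)(x-\beta)$ modulo a maximal ideal, then
\[S^3\Delta\equiv(\alpha\beta-S)(\alpha^2-S)(\beta^2-S).\]
We call the ideal \emph{generic at $p$} if it does not contain $\Delta$. Either or both of $\alpha$, $\beta$ may be zero.

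\begin{thm}\label{thm:main}
Let $p\geqslant5$. The operator $\Delta$ annihilates $\rH^i_!(X_{\FF_p},\omega^2)$ for $i=2,3$. In particular, these groups vanish after localisation at any maximal ideal which is generic at $p$.
\end{thm}

The ideals considered in \cite{CG} have $S=1$ and satisfy $(\alpha^2-1)(\beta^2-1)(\alpha^2\beta^2-1)\neq0$, so they are generic at $p$. We do not prove the conjecture at non-Eisenstein ideals containing $\Delta$. Note also that genericity is a condition on Hecke eigenvalues, and that we make no claim about the restriction to $p$ of the Galois representations attached to classes in $\rH^2$.

By Serre duality the theorem concerns $\rH^0$ and $\rH^1$ in weight $1$, and the strategy is to factor $\Delta$ through a group which is zero. The special fibre at Klingen level is the union of a multiplicative component $W$ and an \'etale component, meeting along a surface $R$. In \S\ref{sec:geometry} we show that $\rH^1(W,\omega(-R))=0$. The reason is that Frobenius is injective on the cohomology groups which control it, while a high power of Frobenius takes its values in a zero group. In \S\ref{sec:hecke} we construct a Hecke operator $J$ from prime-to-$p$ level to Klingen level which, in weight $1$, is integral and vanishes on the \'etale component. Modulo $p$ it therefore maps $\omega$ to $\omega(-R)$. Macdonald's formula shows that its trace is congruent to $\Delta$.

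The use of Frobenius goes back to Szpiro \cite{Sz} and, with logarithmic poles, to Esnault and Viehweg \cite{EV}. The varieties on which we use it are flag strata in the sense of Ekedahl and van der Geer \cite{EG}. The importance of the multiplicative Klingen locus in weight $(j,2)$ is due to Pilloni \cite{Pi}, and we follow \cite{Pi,FP} in defining Hecke operators at $p$ by Grothendieck duality and testing their integrality on the ordinary locus.

The consequence relevant to patching is the following.

\begin{cor-non}[Corollary~\ref{cor:balanced}]
Let $\fm$ be non-Eisenstein and generic at $p$, and let $\Gamma$ be a $p$-group of diamond operators acting freely on $X$. Then the Pontryagin dual of $\rH^0(X,\omega^2\otimes E/\cO)_\fm$ has a presentation over $\cO[\Gamma]$ with $b$ generators and $a$ relations, where
\[|\Gamma|\,(b-a)=\dim\rH^0(X_E,\omega^2)_\fm-\dim\rH^1(X_E,\omega^2)_\fm.\]
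\end{cor-non}

This is the input which was missing in \cite{CG} for $j=2$ (see Remark~\ref{rem:CG}).

\subsection*{Notation}
We fix a prime $p\geqslant5$, an algebraic closure $k$ of $\FF_p$ and a neat open compact subgroup $K^p\subset\GSp_4(\mathbb A_f^p)$. We let $E/\QQ_p$ be a sufficiently large finite extension, with valuation ring $\cO$ and residue field $\FF$. The valuation $\val$ is normalised by $\val(p)=1$. Base change is indicated by a subscript. Pull-backs of automorphic bundles and of $D$ keep their names, and $K_M$ is the canonical bundle of a smooth variety $M$.

\section{Siegel threefolds in finite characteristic}\label{sec:geometry}

\subsection{Integral models}\label{sec:models}

Let $Y/\ZZ_p$ be the moduli space of principally polarised abelian surfaces with level $K^p$. We use the following facts from \cite{FC,Lan}. There is a smooth projective toroidal compactification $X$ whose boundary $D$ is a relative simple normal crossings divisor. The Hodge bundle $\cE$ on $X$ has rank $2$ and determinant $\omega$, and the Kodaira--Spencer map gives
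\[\Sym^2\cE\simeq\Omega^1_X(\log D),\qquad K_X\simeq\omega^3(-D).\]
The minimal compactification $X^*$ is normal, projective and flat over $\ZZ_p$. Its boundary is flat of relative dimension $1$, and we let $\cI$ be its ideal sheaf. The bundle $\omega$ descends along $\pi:X\to X^*$ to an ample line bundle. The special fibre $X_k^*$ is normal \cite[Prop.~7.2.4.3]{Lan}, so that $\pi_*\cO_{X_k}=\cO_{X_k^*}$. Moreover $\mathrm R\pi_*\cO_X(-D)=\cI$ by \cite[\S8.2]{AIP}.

The non-ordinary locus of $Y_k$ has dimension $2$, the supersingular locus is a proper curve, and the superspecial locus is finite. A superscript $\circ$ will denote the complement of the points lying over the supersingular locus of $Y_{\FF_p}$. In particular $X^\circ$ contains the whole boundary. For $i\leqslant1$ the maps
\begin{equation}\label{eq:inj}
\rH^i(X_k^*,\omega)\to\rH^i(X_k,\omega)\to\rH^i(X_k^\circ,\omega)
\end{equation}
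are injective: the first by the Leray spectral sequence, the second because we remove a subset of codimension $2$ from a smooth variety.

\subsection{Flag strata and partial Hasse invariants}

Let $\cH$ be the canonical extension to $X_k$ of the first de Rham cohomology of the universal abelian surface. It is a symplectic bundle of rank $4$ with a logarithmic connection, and $\cE\subset\cH$ is Lagrangian. Verschiebung extends over the boundary to a horizontal surjection $\Ver:\cH\to\cE^{(p)}$ with Lagrangian kernel (see \cite[\S5]{EG}). Its restriction to $\cE$ is invertible exactly on the ordinary locus, and vanishes exactly at the superspecial points.

On the $\PP^1$-bundle $\PP(\cE)$ over $X_k$ we have the universal sequence $0\to L_1\to\cE\to L_2\to0$, so that $\omega=L_1L_2$, and the horizontal subbundles
\[C_1=C_3^\perp\ \subset\ C_2=\ker(\Ver)\ \subset\ C_3=\Ver^{-1}(L_1^{p}).\]
Their graded pieces are $\cH/C_3=L_2^p$, $C_3/C_2=L_1^p$, $C_2/C_1=L_1^{-p}$ and $C_1=L_2^{-p}$. Define closed subschemes
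\[W=\{L_1\subset C_3\}\ \supset\ Z=\{L_1\subset C_2\}\ \supset\ P=\{L_1=C_1\}.\]
Thus $W$ is the zero scheme of a section of $L_1^{-1}L_2^p$ on $\PP(\cE)$, $Z$ is that of a section of $L_1^{p-1}$ on $W$, and $P$ is that of a section of $L_1^{-p-1}$ on $Z$. We let $R\subset W$ be the zero scheme of the map $L_2\to\cH/C_3$, which is a section of $L_2^{p-1}$. The product of the equations of $Z$ and $R$ is the Hasse invariant.

\begin{lem}\label{lem:strata}
\begin{enumerate}[(i)]
\item The schemes $W$, $Z$, $P$ are smooth of pure dimensions $3$, $2$, $1$, and transversal to $D$.
\item Away from the superspecial points, $W\to X_k$ is finite flat of degree $p+1$ and $Z\to X_k$ is a closed immersion onto the non-ordinary locus. The first map is \'etale over the ordinary locus.
\item We have $K_W(D)=L_1^3L_2^{p+2}$ and $K_Z(D)=\omega^{p+2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The connection induces a map from the logarithmic tangent bundle of $\PP(\cE)$ to $\Hom(L_1,\cH/L_1)$. It is surjective, because vertical vectors map onto $\Hom(L_1,\cE/L_1)$ and, by Kodaira--Spencer, the logarithmic tangent bundle of $X_k$ maps onto $\Hom(L_1,\cH/\cE)$. As $C_i$ is horizontal, the logarithmic derivative of the section $L_1\to\cH/C_i$ along its zero scheme is the composite of this map with the projection to $\Hom(L_1,\cH/C_i)$. It is therefore surjective, which proves (i).

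On a fibre of $\PP(\cE)$ the equation of $W$ is $\Ver(v)\wedge v^{(p)}=0$. This form of degree $p+1$ vanishes identically only if $\Ver|_\cE=0$. At an ordinary point it is $v_1v_2^p-v_2v_1^p$ in a suitable basis, so it has distinct roots. The equations of $Z$ are $\Ver(v)=0$, which are linear. This proves (ii). Finally $K_{\PP(\cE)}(D)=\omega^3L_1L_2^{-1}$, and (iii) follows by adjunction.
\end{proof}

It follows that $\omega$ is nef and big on every component of $W$ and of $Z$, and that $R$ is a Cartier divisor on $W$ with no component in $D$.

\begin{lem}\label{lem:nef}
The line bundle $\omega'=L_1L_2^p$ is nef on $Z$. On each component of $Z$, put $\deg\cM=2(\cM\cdot\omega)/(\omega\cdot\omega)$. Then
\[\deg L_1=1-p,\qquad\deg L_2=p+1,\qquad\deg\cO(P)=p^2-1.\]
\end{lem}

\begin{proof}
On $Z$ both $\cE$ and $C_2$ lie in $L_1^\perp$, so there is a map
\[L_2\to L_1^\perp/C_2\simeq(C_2/L_1)^{-1}\simeq L_1\omega^p.\]
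It vanishes exactly where $\cE=C_2$, that is, over the superspecial points. Its divisor $B$ is thus supported on fibres of $\PP(\cE)$, and $\cO(B)=L_1^{p+1}L_2^{p-1}$. The degrees follow from $\deg\cO(B)=0$ and $\deg\omega=2$.

We have $\omega'^{\,p^2-1}=\cO\big(p(p+1)B+(p^2+1)P\big)$, so nefness need only be tested on the components of $B$ and $P$. On a fibre of $\PP(\cE)$ the degree of $\omega'$ is $p-1$. On $P$ we have $L_1=C_1=L_2^{-p}$, so $\omega'$ is trivial.
\end{proof}

\subsection{Injectivity of Frobenius}

\begin{lem}\label{lem:frob}
Let $M$ be a smooth connected projective $k$-variety of dimension $2$ or $3$, let $P$ be a smooth divisor on $M$, possibly empty, and let $0\leqslant a<p$. Let $\cN$ be a line bundle such that $\cA=(\cN^p(aP))^{-1}$ is nef and big. If $\Hom(\cA^{p^n},\Omega^1_M(\log P))=0$ for all $n\geqslant0$, then $\rH^i(M,\cN)=0$ for $i=0,1$.
\end{lem}

\begin{proof}
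Let $F$ be the absolute Frobenius. A rational function with zero differential is a $p$-th power, so it is regular if its poles have order less than $p$. The canonical connection on $\cN^p$ therefore gives an exact sequence
\[0\to\cN\to F_*\cA^{-1}\to F_*\big(\cA^{-1}\otimes\Omega^1_M(\log P)\big).\]
By hypothesis the cokernel of the first map has no non-zero global section. Hence $\rH^i(M,\cN)$ injects into $\rH^i(M,\cA^{-1})$ for $i\leqslant1$. Repeating the argument with $a=0$, it injects into $\rH^i(M,\cA^{-p^n})$ for every $n$.

For $i=0$ this group is zero. For $i=1$ we use Szpiro's theorem \cite[Prop.~2.1]{Sz}: if $\cA$ is nef and big on a smooth projective surface, then $\rH^1(\cA^{-m})=0$ for large $m$. The same holds on a threefold. Indeed, by Fujita's vanishing theorem \cite{Fu} there is a smooth very ample surface $\Sigma\subset M$ with $\rH^2(M,K_M(\Sigma)\otimes\cA^m)=0$ for all $m\geqslant0$. By duality $\rH^1(M,\cA^{-m})$ injects into $\rH^1(\Sigma,\cA^{-m})$, and $\cA|_\Sigma$ is nef and big.
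\end{proof}

\begin{prop}\label{prop:vanishing}
We have $\rH^i(W,\omega(-R))=0$ for $i=0,1$.
\end{prop}

\begin{proof}
As $\omega(-R)=L_1L_2^{2-p}$, the equation of $Z$ gives an exact sequence
\[0\to\omega^{2-p}\to\omega(-R)\to L_1L_2^{2-p}|_Z\to0.\]
We apply Lemma~\ref{lem:frob} to the two outer terms, one connected component at a time.

On $W$ take $\cN=\omega^{2-p}$ and the empty divisor, so that $\cA=\omega^{p(p-2)}$. Let $\cM\to\Omega^1_W$ be a non-zero map from a line bundle. Since $\Sym^2\cE\to\Omega^1_W(\log D)$ is generically bijective, the exterior product gives a non-zero map $\bigwedge^2\Sym^2\cE\to K_W(D)\otimes\cM^{-1}$. Hence one of $L_1^3L_2$, $L_1^2L_2^2$, $L_1L_2^3$ maps non-trivially to $L_1^3L_2^{p+2}\cM^{-1}$. Both $L_1^{p-1}$ and $L_2^{p-1}$ are effective on $W$, so
\[\cM\cdot\omega\cdot\omega\leqslant(L_1^3L_2^{p+2})\cdot\omega\cdot\omega\leqslant(p+2)\,\omega\cdot\omega\cdot\omega.\]
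As $p(p-2)>p+2$, the bundle $\cM$ is not a positive power of $\cA$, and the lemma applies.

On $Z$ take $\cN=L_1L_2^{2-p}$, the divisor $P$ and $a=2$. Then $\cA=L_1^{p+2}L_2^{p(p-2)}$, and
\[\cA^{p-1}=\omega^{4p}\,\omega'^{\,p^2-3p-2}\]
is nef and big by Lemma~\ref{lem:nef}. Let $\cM\to\Omega^1_Z(\log P)$ be non-zero. The map $\Sym^2\cE\to\Omega^1_Z(\log(D+P))$ is generically surjective by Lemma~\ref{lem:strata}(ii). As before, one of $L_1^2$, $L_1L_2$, $L_2^2$ maps non-trivially to $\omega^{p+2}(P)\otimes\cM^{-1}$. With the degrees of Lemma~\ref{lem:nef} this gives
\[\deg\cM\leqslant2(p+2)+(p^2-1)+2(p-1)=p^2+4p+1.\]
On the other hand $\deg\cA=p^3-2p^2-3p+2$, which is larger for $p\geqslant5$. So the lemma applies again.
\end{proof}

\subsection{Klingen level}\label{sec:klingen}

Let $Y_\Kl\to Y$ be the moduli space of finite flat subgroups $H\subset A[p]$ of order $p$. It is proper over $Y$, regular, and flat over $\ZZ_p$ (see \cite[\S6]{GT}). Locally $H$ has Oort--Tate parameters \cite{OT} whose product is a unit multiple of $p$. The first vanishes when $H$ has height one. Such subgroups correspond to lines in $\mathrm{Lie}(A)$ stable under the $p$-th power map, so its divisor is the part $W_Y$ of $W$ lying over $Y$. On $W_Y$ the second parameter is, up to a unit, the $p$-th power map on $\mathrm{Lie}(H)=L_2^{-1}$. Its divisor $Y^e$ therefore satisfies
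\begin{equation}\label{eq:restriction}
\omega(-Y^e)|_{W_Y}=\omega(-R).
\end{equation}
The generic points of $Y^e$ are ordinary with $H$ \'etale, and $p$ is a local equation of $Y^e$ there. The supersingular locus of $Y_\Kl$ lies in $W_Y$, so it has dimension $1$ by Lemma~\ref{lem:strata}(ii).

Let $X_\Kl^{*\circ}$ be the normalisation of $X^{*\circ}$ in the generic fibre of $Y_\Kl$. It is finite over $X^{*\circ}$, and its part over $Y^\circ$ is $Y_\Kl^\circ$. Since $W^\circ$ is normal, the map $W_Y^\circ\to Y_\Kl^\circ$ extends to a morphism $W^\circ\to X_\Kl^{*\circ}$.

\section{Hecke operators at $p$ in weight $1$}\label{sec:hecke}

\subsection{Operators on lattices}\label{sec:lattices}

Let $V$ be a symplectic $\QQ_p$-vector space of dimension $4$. The letters $\Lambda,\Lambda'$ denote lattices which are self-dual up to a scalar. When $\Lambda$ is given, we scale the form so that $\Lambda$ is self-dual. We say that $\Lambda'$ is at \emph{distance} $n\geqslant1$ from $\Lambda$ in the \emph{direction} of a line $H\subset\Lambda/p\Lambda$ if $\Lambda$ has a symplectic basis $e_1,e_2,e_{-2},e_{-1}$ with
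\[\Lambda'=\langle p^{-n}e_1,e_2,e_{-2},p^ne_{-1}\rangle,\qquad H=\FF_pe_1.\]
There are $p^{4n-3}$ such lattices in each direction. For a function $f$ on lattices, let $(J_nf)(\Lambda,H)$ be the sum of its values on them, and put
\[(s_nf)(\Lambda)=\sum_H(J_nf)(\Lambda,H),\qquad(zf)(\Lambda)=f(p^{-1}\Lambda),\qquad(tf)(\Lambda)=\sum_{\Lambda'}f(\Lambda'),\]
the last sum being over the $\Lambda'\supset\Lambda$ such that $\Lambda'/\Lambda$ is Lagrangian in $p^{-1}\Lambda/\Lambda$.

If $A$ is a point of $Y$ in characteristic zero and $\Lambda=T_pA$, a lattice $\Lambda'$ defines a quasi-isogeny $\varphi:A\to A'$. For a section $f$ of $\omega^\kappa$ we put $f(\Lambda')=\varphi^*f(A')$, and the formulas above become Hecke operators. The normalised operators are $Q=p^{-1}(s_1+1)$ in both weights $1$ and $2$, and
\[T=p^{-3}t,\quad S=p^{-4}z\ \text{ in weight }2,\qquad T_1=p^{-2}t,\quad S_1=p^{-2}z\ \text{ in weight }1.\]
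Put $\tau=p^{-2}t^2z^{-1}=T^2S^{-1}=T_1^2S_1^{-1}$. Then $\Delta=(Q-1)((Q+1)^2-\tau)$ is the same combination of double cosets in the two weights. Finally we define
\[J=p^{-3}J_3.\]

\begin{lem}\label{lem:macdonald}
The operator $p^{-3}s_3$ belongs to $\ZZ[Q,\tau]$ and is congruent to $\Delta$ modulo $p\ZZ[Q,\tau]$.
\end{lem}

\begin{proof}
Write $x^{\pm1},y^{\pm1},1$ for the Satake parameters in the five-dimensional representation of the dual group. Then
\[Q=p(x+x^{-1}+y+y^{-1}+1),\qquad\tau=p(x+2+x^{-1})(y+2+y^{-1}).\]
For $n\geqslant1$, Macdonald's formula \cite{Ma} reads
\[s_n=p^{2n}\sum x^n\,\frac{(1-p^{-1}x^{-1})(1-p^{-1}x^{-1}y)(1-p^{-1}x^{-1}y^{-1})}{(1-x^{-1})(1-x^{-1}y)(1-x^{-1}y^{-1})},\]
the sum being over the four substitutions $(x,y)\mapsto(x^{\pm1},y),(y^{\pm1},x)$. Put $r=Q-p$. The elements $px^{\pm1}$, $py^{\pm1}$ are the roots of
\[\Pi(\xi)=\xi^4-r\xi^3+p(\tau-2Q)\xi^2-p^2r\xi+p^4.\]
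Substituting $x=\xi/p$ and $y+y^{-1}=r/p-x-x^{-1}$, we obtain
\[p^{-n}s_n=\frac1p\sum_{\Pi(\xi)=0}\frac{\xi^{n-1}(\xi-1)(\xi+p)\big((p+1)\xi^2-r\xi+p(p+1)\big)}{\Pi'(\xi)}.\]
For $n=3$ we eliminate $\xi^4-r\xi^3$ by means of $\Pi(\xi)=0$, which gives
\[p^{-3}s_3=\sum_{\Pi(\xi)=0}\frac{(\xi-1)(\xi+p)\big(\xi^4+(p+1+2Q-\tau)\xi^2+pr\xi-p^3\big)}{\Pi'(\xi)}.\]
The sum $\sum\xi^m/\Pi'(\xi)$ is zero for $0\leqslant m\leqslant2$. For $m\geqslant3$ it is the complete symmetric polynomial of degree $m-3$ in the roots, so it lies in $\ZZ[Q,\tau]$ and is congruent to $Q^{m-3}$, because $\Pi\equiv\xi^3(\xi-Q)$. The numerator is congruent to $\xi^3(\xi-1)(\xi^2+1+2Q-\tau)$, and the lemma follows.
\end{proof}

For a pair $(\Lambda,H)$, let $\Lambda_H\subset\Lambda$ be the preimage of $H^\perp$. The self-dual lattices $\Lambda'\supset\Lambda_H$ correspond to the $p+1$ lines of the symplectic plane $\Lambda_H^\vee/\Lambda_H$. They are $\Lambda$ and the $p$ lattices at distance $1$ in the direction $H$. Each carries a unique line $H'$ with $\Lambda'_{H'}=\Lambda_H$, namely the image of $p\Lambda_H^\vee$. We call these $p+1$ pairs the \emph{pencil} of $(\Lambda,H)$. For a function $F$ on pairs, put
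\[(u_0F)(\Lambda,H)=\sum_{\substack{(\Lambda',H')\text{ in the pencil}\\\Lambda'\neq\Lambda}}F(\Lambda',H'),\qquad(u_1F)(\Lambda,H)=\sum_{H'\not\subset H^\perp}F(\Lambda,H'),\]
and $u=u_0u_1$. Viewing $f$ as a function on pairs which does not depend on $H$, we have
\begin{equation}\label{eq:recursion}
uf=p^3J_1f,\qquad uJ_nf=J_{n+1}f\quad(n\geqslant1).
\end{equation}
The first formula is clear. For the second, the lattice $\langle p^{-1}e_1,e_2,e_{-2},pe_{-1}\rangle$ with the line spanned by $pe_{-1}$ belongs to the pencil of $(\Lambda,\FF_pe_1)$. The lattice $\langle p^{-n-1}e_1,e_2,e_{-2},p^{n+1}e_{-1}\rangle$ is at distance $n$ from it, in a direction not orthogonal to that line. So every term of $J_{n+1}$ occurs in $uJ_n$, and both have $p^{4n+1}$ terms.

\subsection{Divisibility}

The following is a model for the behaviour of these operators at an ordinary point. Fix a Lagrangian subspace $V^m\subset V$, and let $N\simeq\Sym^2V^m$ be the unipotent radical of its stabiliser. Put $\Lambda^m=\Lambda\cap V^m$, and let $v(\Lambda)$ be the logarithm to base $p$ of the volume of $\Lambda^m$, for a Haar measure giving volume $1$ to some lattice. A line $H$ is \emph{multiplicative} if it lies in $\Lambda^m/p\Lambda^m$, and \emph{\'etale} otherwise.

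Fix a locally constant character $\psi$ of $N$, and consider $\overline\QQ_p$-valued functions on lattices or on pairs which transform under $N$ by $\psi$. All the operators of \S\ref{sec:lattices} preserve this property. By orthogonality of characters:
\begin{itemize}
\item[$(*)$] the sum of such a function $F$ over a finite orbit $Ux$ of a subgroup $U\subset N$ is $0$ or $|Ux|\,F(x)$.
\end{itemize}
We say that $f$ is \emph{integral} if $\val f(\Lambda)\geqslant v(\Lambda)$ for all $\Lambda$. We say that $F$ has \emph{type} $(a,b)$ if $\val F(\Lambda,H)-v(\Lambda)$ is at least $a$ for all multiplicative $H$, and at least $b$ for all \'etale $H$.

\begin{lem}\label{lem:div}
If $f$ is integral, then so are $T_1f$, $Qf$ and $S_1^{\pm1}f$, and $Jf$ has type $(0,1)$.
\end{lem}

\begin{proof}
The claim for $S_1^{\pm1}$ follows from $v(p^{-1}\Lambda)=v(\Lambda)+2$. Let $N_\Lambda$ be the stabiliser of $\Lambda$ in $N$. A lattice occurring in $t$ has $v(\Lambda')-v(\Lambda)=0,1$ or $2$, and its $N_\Lambda$-orbit has $p^3$, $p$ or $1$ elements respectively. So $T_1f$ is integral by $(*)$.

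We next describe a pencil. The image of $\Lambda_H^\vee\cap V^m$ in $\Lambda_H^\vee/\Lambda_H$ is isotropic. It is non-zero: if $H$ is spanned by $e\in\Lambda^m$ it contains $p^{-1}e$, and if $H$ is \'etale then $\Lambda^m\not\subset\Lambda_H$. It is therefore a line $\ell_0$, spanned by some $w\in V^m$. The $p$ pairs attached to the other lines have $\Lambda'^m=\Lambda_H\cap V^m$ and $H'$ spanned by $pw$. Thus they are multiplicative, with a common value $v_0$ of $v$. They form one orbit under the transvections $x\mapsto x+cp\langle w,x\rangle w$, $c\in\ZZ_p$, which lie in $N$. The pair attached to $\ell_0$ is \'etale and has $v=v_0+1$. By $(*)$ it follows that
\begin{equation}\label{eq:u0}
u_0\ \text{ takes type }(a,b)\text{ to type }(\min(a,b+1),\,a).
\end{equation}
It also follows that $F_1=J_1f+f$, which is the sum of $f$ over the pencil, has type $(1,0)$.

The \'etale lines of $\Lambda/p\Lambda$ fall into $N_\Lambda$-orbits of size $p^2$. Hence $\sum_HF_1(\Lambda,H)$ has valuation at least $v(\Lambda)+1$. This sum is the value of $(s_1+1+p+p^2+p^3)f$ at $\Lambda$, so $Qf$ is integral.

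We claim that
\begin{equation}\label{eq:u1}
u_1\ \text{ takes type }(a,b)\text{ to type }(b+2,\,\min(a,b+1)).
\end{equation}
If $H$ is multiplicative, the lines not in $H^\perp$ are \'etale and form an $N_\Lambda$-stable set, which gives the first entry. Let $H$ be \'etale, and let $e$ span the multiplicative line in $H^\perp$. The multiplicative lines contribute at least $a$, and the sum over all \'etale lines contributes at least $b+2$. We must subtract the sum over the \'etale lines in $H^\perp$. These fall into families spanned by $e'+ce$, $c\in\FF_p$. Each family is an orbit of the subgroup $\{n\in N_\Lambda:ne'\in e'+\FF_pe\}$, so it contributes at least $b+1$. This proves \eqref{eq:u1}.

By \eqref{eq:u0} and \eqref{eq:u1}, $u$ takes type $(a,b)$ to type $(\min(a+1,b+2),\,b+2)$. So $uF_1$ has type $(2,2)$ and $u^2F_1$ has type $(3,4)$. By \eqref{eq:recursion},
\[J_1f=F_1-f,\qquad J_2f=uF_1-p^3J_1f,\qquad J_3f=u^2F_1-p^3J_2f.\]
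These have types $(0,0)$, $(2,2)$ and $(3,4)$ respectively, so $Jf$ has type $(0,1)$.
\end{proof}

\subsection{Action on coherent cohomology}\label{sec:action}

A \emph{finite kernel} from a coherent sheaf $\cF'$ on $M'$ to a coherent sheaf $\cF$ on $M$ consists of a closed subscheme $C\subset M\times M'$, finite over $M$, and a map $p_{1*}p_2^*\cF'\to\cF$, where $p_1,p_2$ are the projections from $C$. It induces a map $\RG(M',\cF')\to\RG(M,\cF)$, which does not change when $C$ is enlarged. Finite kernels can be pulled back along morphisms to $M$, and composed by taking fibre products. If $M$ is reduced and $\cF$ is torsion-free, two finite kernels which agree at the generic points of $M$ agree on a common enlargement, and so induce the same map.

\begin{prop}\label{prop:kernel}
\begin{enumerate}[(i)]
\item Every $h\in\ZZ_p[T_1,Q,S_1^{\pm1}]$ defines finite kernels on $X^{*\circ}$ from $\omega$ to $\omega$ and from $\omega\otimes\cI$ to $\omega\otimes\cI$.
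\item The operator $J$ defines a finite kernel from $\omega$ on $X^{*\circ}$ to $\omega$ on $X_\Kl^{*\circ}$. Over $Y_\Kl^\circ$ it takes its values in $\omega(-Y^e)$.
\item Let $C$ be the closure of the support of $h$ in $Y\times Y$ (resp.\ of $J$ in $Y_\Kl\times Y$). The kernel extends over the supersingular locus to a morphism $\mathrm Rp_{1*}p_2^*\omega\to\omega$ on $Y$ (resp.\ $\mathrm Rp_{1*}p_2^*\omega\to\omega(-Y^e)$ on $Y_\Kl$).
\end{enumerate}
\end{prop}

\begin{proof}
We prove (i) and (ii) together. Write $h$ for the operator, $M$ for $X^{*\circ}$ or $X_\Kl^{*\circ}$, and $C\subset M\times X^*$ for the reduced closure of the support of $h$ in characteristic zero. A point of $C$ is the specialisation of an isogeny of bounded $p$-power degree. By semistable reduction, the abelian parts of its two projections are related by such an isogeny. Away from the supersingular locus, the $p$-divisible group of the abelian part is a product of an \'etale group, a multiplicative group and a formal group of dimension at most $1$. It thus has finitely many subgroups of bounded order. Therefore $C$ is quasi-finite, hence finite, over $M$, and $p_2(C)\subset X^{*\circ}$.

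The sum defining $h$ gives the kernel over the interior of the generic fibre. As $M$ is normal and its boundary has codimension $2$, it remains to consider the generic points of the special fibre, which are ordinary. Since $\cO_C$ is generated by functions on the two factors, we must show that $hf$ is integral there for every integral local section $f$ of $\omega$, and that $Jf$ is divisible by $p$ where $H$ is \'etale. This may be checked in the completed local ring at a general closed point of each component.

Let $A$ be the universal deformation of an ordinary point, $\Lambda$ its Tate module at a geometric generic point, $V=\Lambda[1/p]$, and $V^m$ the rational Tate module of its multiplicative part. We use Serre--Tate theory \cite{Ka}. The deformation ring $\cR$ is topologically spanned over the Witt vectors by monomials $q^\mu$, with $\mu$ in a lattice of the dual space $N^\vee$. A choice of compatible $p$-power roots defines $q^\mu$ for all $\mu\in N^\vee$, and a Lagrangian complement $V^e$ of $V^m$. Each lattice can be written as $\Lambda'=n(\Lambda'^m\oplus\Lambda'^e)$ with $n\in N$ and $\Lambda'^e\subset V^e$. The corresponding $A'$ has the following properties.
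\begin{itemize}
\item Its closed fibre depends only on the $N$-orbit of $\Lambda'$.
\item Its Serre--Tate monomials are $\psi_\mu(n)q^\mu$, where $\psi_\mu$ is the character of $N$ attached to $\mu$, and $\mu$ runs through a lattice depending only on that orbit.
\item A canonical basis of $\omega_{A'}$ pulls back to $p^{v(\Lambda')-v(\Lambda)}$ times a canonical basis of $\omega_A$.
\end{itemize}
Normalise $v(\Lambda)=0$. The finitely many values $f(\Lambda')$ occurring in $hf$ lie in $\cR'[1/p]$ for a finite $\cR$-algebra $\cR'$. They depend linearly and continuously on the expansions of $f$ at the closed fibres of the $A'$, one expansion for each orbit. We may therefore replace one of these expansions by a monomial and the others by zero. Then $f$ becomes $q^\mu$ times an integral function transforming by $\psi_\mu$, and Lemma~\ref{lem:div} gives the required divisibility in $\cR'$. It descends to the completed local ring of $M$, which is normal.

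In characteristic zero, $h$ preserves vanishing along the boundary. As the boundary is flat over $\ZZ_p$, the kernel in (i) preserves $\omega\otimes\cI$.

For (iii), let $\cM$ denote $\omega$ or $\omega(-Y^e)$. The scheme $C$ is flat over $\ZZ_p$ of pure dimension $4$, and $p_1$ is proper because good reduction is invariant under isogeny. The target of $p_1$ is regular. Hence $p_1^!\cM$ is a dualising complex on $C$ in degrees $\geqslant0$, and its zeroth cohomology sheaf satisfies Serre's condition $(S_2)$ \cite[Tag 0AWE]{St}. By adjunction, the finite kernel is a map from $p_2^*\omega$ to this sheaf over $C^\circ$. The complement of $C^\circ$ lies in a product of two supersingular loci, so it has dimension at most $2$. The map therefore extends uniquely to $C$, and adjunction gives the desired morphism.
\end{proof}

For $h\in\ZZ_p[T_1,Q,S_1^{\pm1}]$ the morphisms of (i) and (iii) agree on $Y^\circ=Y\cap X^{*\circ}$. They glue by the Mayer--Vietoris sequence, and they do so uniquely because over $Y^\circ$ they are maps of sheaves. We obtain compatible endomorphisms of $\RG(X^*,\omega)$ and of $\RG(X^*,\omega\otimes\cI)=\RG(X,\omega(-D))$. Over $X^{*\circ}$ the construction is additive and multiplicative in $h$, and commutes with the Hecke operators away from $p$, as can be seen at the generic points. Modulo $p$, restriction to $X^{*\circ}$ is injective in degrees $0$ and $1$, so in these degrees we have an action of the algebra.

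\section{Vanishing in weight $2$}

\subsection{Duality}\label{sec:duality}

The complex $\RG(X,\omega^2)$ is dual to $\RG(X,\omega(-D))[3]$. For a quasi-isogeny with multiplier $p^a$, the map $\varphi^*$ on $\omega^3$ is $p^{3a}$ times the natural identification of canonical bundles. The transposes of $s_1$, $t$, $z$ are therefore $s_1$, $p^3tz^{-1}$, $p^6z^{-1}$. Accordingly, we let a polynomial in $T$, $Q$, $S^{\pm1}$ act on $\RG(X,\omega^2)$ as the transpose of the same polynomial in $T_1S_1^{-1}$, $Q$, $S_1^{\mp1}$. This substitution fixes $\tau$ and $\Delta$.

In characteristic zero these are the usual Hecke operators. The same is true on $\rH^0(X_{\ZZ/p^n},\omega^2)$. Indeed, by Grothendieck duality the transpose is induced by the dual kernel. Over the ordinary locus, where both projections are finite and sections lift locally to characteristic zero, that kernel is the transposed sum.

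\subsection{Proof of the main theorem}

We first prove the statement in weight $1$.

\begin{prop}\label{prop:weightone}
The operator $\Delta$ annihilates $\rH^i(X_k^*,\omega)$ for $i=0,1$.
\end{prop}

\begin{proof}
Pull the kernel $J$ back along $W^\circ\to X_\Kl^{*\circ}$. By Proposition~\ref{prop:kernel}(ii) and \eqref{eq:restriction}, it takes its values in $\omega(-R)$ over $W_Y^\circ$. It then does so over $W^\circ$, since $R$ has no component in the boundary. We obtain a map
\[\bar J:\rH^i(X_k^{*\circ},\omega)\to\rH^i(W^\circ,\omega(-R)).\]
Let $\Tr:\rH^i(W^\circ,\omega(-R))\to\rH^i(X_k^\circ,\omega)$ be induced by the trace of the finite flat map $W^\circ\to X_k^\circ$. At an ordinary generic point we have $p^{-3}s_3f=\sum_H(Jf)(\Lambda,H)$. The \'etale lines contribute a multiple of $p$, and the multiplicative lines give the trace from $W$. So the finite kernels $\Tr\circ\bar J$ and $p^{-3}s_3$ agree at the generic points of $X_k^\circ$. By Lemma~\ref{lem:macdonald},
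\begin{equation}\label{eq:factor}
\Tr(\bar Jc)=(\Delta c)|_{X_k^\circ}\qquad\text{for all }c\in\rH^i(X_k^*,\omega).
\end{equation}

Now reduce modulo $p$ the morphism of Proposition~\ref{prop:kernel}(iii) for $J$. As $C$ is flat over $\ZZ_p$, we get maps
\[\rH^i(Y_k,\omega)\to\rH^i(C_k,p_2^*\omega)\to\rH^i(Y_{\Kl,k},\omega(-Y^e))\to\rH^i(W_Y,\omega(-R)).\]
The image of $c|_{Y_k}$ agrees with $\bar Jc$ on $W_Y\cap W^\circ$. Since $W=W_Y\cup W^\circ$, the Mayer--Vietoris sequence shows that $\bar Jc$ comes from $\rH^i(W,\omega(-R))$. This group is zero by Proposition~\ref{prop:vanishing}. Hence $\bar Jc=0$, and $\Delta c=0$ by \eqref{eq:factor} and \eqref{eq:inj}.
\end{proof}

Let $i\leqslant1$. The natural map $\iota:\rH^i(X_k,\omega(-D))\to\rH^i(X_k,\omega)$ factors through the Hecke equivariant map $\rH^i(X_k,\omega(-D))\to\rH^i(X_k^*,\omega)$. By Proposition~\ref{prop:weightone}, the image of $\Delta$ on $\rH^i(X_k,\omega(-D))$ lies in $\ker\iota$. Under Serre duality, $\rH^{3-i}_!(X_k,\omega^2)$ is the annihilator of $\ker\iota$. It is therefore killed by the transpose of $\Delta$, which is $\Delta$. Since cohomology commutes with the extension $k/\FF_p$, this proves Theorem~\ref{thm:main}.\qed

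\subsection{Non-Eisenstein ideals}

Let $\TT^p$ be the Hecke algebra over $\cO$ at the primes different from $p$ where $K^p$ is hyperspecial, and put $\TT=\TT^p[T,Q,S^{\pm1}]$. Let $\fm$ be a maximal ideal of $\TT$ with residue field $\FF$. We write $\rH^i(X_E,\omega^2)_\fm$ for the sum of the generalised eigenspaces whose eigenvalues reduce to $\fm$.

\begin{defi}
We call $\fm$ \emph{non-Eisenstein} if some element of $\TT^p\setminus\fm$ annihilates $\rH^2(D_\FF,\omega^2)$.
\end{defi}

The group $\rH^2(D_\FF,\omega^2)$ is dual to $\rH^0(D_\FF,\omega)$, which consists of elliptic modular forms of weight $1$ on the boundary curves of $X^*_\FF$. Its eigensystems have reducible Galois representations, so the condition holds whenever $\fm$ is attached to an absolutely irreducible representation.

\begin{cor}\label{cor:balanced}
Let $\fm$ be non-Eisenstein and generic at $p$. Then $\rH^i(X_\FF,\omega^2)_\fm=0$ for $i=2,3$. Suppose further that $K^p$ is normal in a level $K'^p$, and that $\Gamma=K'^p/K^p$ is a $p$-group acting freely on $X$. Then there is an exact sequence
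\[\cO[\Gamma]^a\to\cO[\Gamma]^b\to\big(\rH^0(X,\omega^2\otimes E/\cO)_\fm\big)^\vee\to0\]
with $|\Gamma|(b-a)=\dim\rH^0(X_E,\omega^2)_\fm-\dim\rH^1(X_E,\omega^2)_\fm$.
\end{cor}

\begin{proof}
Choose $g\in\TT^p\setminus\fm$ annihilating $\rH^2(D_\FF,\omega^2)$, and a multiple $h\in\cO[T,Q,S^{\pm1}]\setminus\fm$ of $\Delta$. For $i=2,3$ the operator $g$ maps $\rH^i(X_\FF,\omega^2)$ into its interior part. So $hg$ kills this group by Theorem~\ref{thm:main}, which proves the first claim.

Only finitely many maximal ideals occur in $\rH^0(X_\FF,\omega^2)$ and $\rH^*(X_E,\omega^2)$. Replacing $g$ and $h$ by suitable multiples, we may assume that $hg$ lies in all of them other than $\fm$. As $\Gamma$ acts freely, $\RG(X_\cO,\omega^2)$ is a perfect complex over the local ring $\cO[\Gamma]$. The constructions of \S\ref{sec:action} are $\Gamma$-equivariant, so $h\circ g$ is an endomorphism of this complex. Its endomorphism ring is finite over $\cO$, and the idempotent $\lim_n(h\circ g)^{n!}$ cuts out a direct summand. Represent this summand by a minimal complex $M^\bullet$ of finite free $\cO[\Gamma]$-modules.

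By the first paragraph, $M^\bullet\otimes_\cO\FF$ has cohomology only in degrees $0$ and $1$. By minimality, the last non-zero term of $M^\bullet$ contributes to this cohomology through its cosocle, and the first one contributes through its socle. Hence $M^\bullet=[\cO[\Gamma]^b\to\cO[\Gamma]^a]$, in degrees $0$ and $1$. The choice of $hg$ gives
\[\rH^0(M^\bullet\otimes E/\cO)=\rH^0(X,\omega^2\otimes E/\cO)_\fm,\qquad\rH^i(M^\bullet\otimes E)=\rH^i(X_E,\omega^2)_\fm.\]
Pontryagin duality yields the presentation, and the Euler characteristic yields $b-a$.
\end{proof}

\begin{rem}\label{rem:CG}
When $\fm$ is attached to an absolutely irreducible Galois representation, Arthur's classification shows that the two dimensions in Corollary~\ref{cor:balanced} are equal (see \cite[\S3.10]{BCGP}). Then $a=b$, so the module is balanced in the sense of \cite[\S3.1]{CG}, as the patching criterion \cite[Prop.~3.3]{CG} requires. According to \cite[\S1.2]{CG}, the vanishing of $\rH^2$ is the only point where the proof of their theorem $R^{\min}\simeq\TT_\fm$ uses $j\geqslant4$. We do not reproduce the rest of their argument.
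\end{rem}

\begin{thebibliography}{99}

\bibitem{A} T.~Alexandre, \emph{Vanishing results for the coherent cohomology of automorphic vector bundles over the Siegel variety in positive characteristic}, Algebra Number Theory 19 (2025).

\bibitem{AIP} F.~Andreatta, A.~Iovita and V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).

\bibitem{BCGP2} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem{C} F.~Calegari, \emph{Reciprocity in the Langlands program since Fermat's Last Theorem}, arXiv:2109.14145.

\bibitem{CG0} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

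\bibitem{CG} F.~Calegari and D.~Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, Duke Math. J. 169 (2020); arXiv:1907.08691.

\bibitem{CGH} F.~Calegari, D.~Geraghty and M.~Harris, \emph{Bloch--Kato conjectures for automorphic motives}, arXiv:1907.08694.

\bibitem{EG} T.~Ekedahl and G.~van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, in Algebra, Arithmetic, and Geometry, Vol.~I, Progr. Math. 269, 2009.

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{FP} N.~Fakhruddin and V.~Pilloni, \emph{Hecke operators and the coherent cohomology of Shimura varieties}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fu} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Lecture Notes in Math. 1016, Springer, 1983.

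\bibitem{GT} A.~Genestier and J.~Tilouine, \emph{Syst\`emes de Taylor--Wiles pour $\GSp_4$}, Ast\'erisque 302 (2005).

\bibitem{Ka} N.~Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, Springer, 1981.

\bibitem{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.

\bibitem{LS} K.-W.~Lan and J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013).

\bibitem{Ma} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{OT} F.~Oort and J.~Tate, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).

\bibitem{Pi} V.~Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. 169 (2020).

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

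\bibitem{Sz} L.~Szpiro, \emph{Sur le th\'eor\`eme de rigidit\'e de Parsin et Arakelov}, Ast\'erisque 64 (1979).

\end{thebibliography}

\end{document}
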